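# The Sinkhorn estimator of the Brenier map is minimax optimal: uniform asymptotics up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a $C^\alpha$ Brenier map, $1<\alpha\le2$, on a smooth convex body with a $C^{\alpha-1}$ source density. Let $\hat T_\varepsilon$ be the entropic map computed from two samples of size $n$. For $d\ge3$ we prove that, uniformly up to the boundary, $\hat T_\varepsilon-T$ equals an explicit boundary layer plus $O(\varepsilon^{\alpha/2}+\sqrt{\varepsilon^{1-d/2}\log n/n})$. An analogous bound holds for $d=2$. Hence the unmodified Sinkhorn estimator attains the minimax rate in the local supremum norm. A two-point extrapolation attains the minimax rate on the whole domain, up to logarithms. At the population level we prove two conjectures of González-Sanz and Nutz. Without regularization, we show that optimal plans are log-Lipschitz stable in the supremum norm under $W_\infty$ perturbations of both marginals. This gives uniform rates for empirical transport maps that are sharp for one sample and sharp up to a logarithm for two.

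## 1. Introduction

### 1.1 Setting

Fix a convex body $\Omega\subset\mathbb R^d$ with $C^2$ boundary, $\beta\in(0,1]$, $\alpha=1+\beta$, and $\Lambda\ge\max\{2,|\Omega|,|\Omega|^{-1}\}$. Let $\mathcal M$ be the class of pairs $(u,\rho)$ where $u\in C^2(\Omega)$, $\rho$ is a probability density on $\Omega$, and $H=D^2u$ and $\rho$ satisfy
$$\Lambda^{-1}I\preceq H\preceq\Lambda I,\qquad \Lambda^{-1}\le\rho\le\Lambda,\qquad |H(x)-H(z)|+|\rho(x)-\rho(z)|\le\Lambda|x-z|^\beta .$$
Put $\mu=\rho\,dx$, $T=\nabla u$, $\nu=T_\#\mu$, and let $v$ be the convex conjugate of $u$. Then $T$ is the Brenier map from $\mu$ to $\nu$. The target $T(\Omega)$ need not be convex.

The entropic potentials of compactly supported probability measures $\mu',\nu'$ solve
$$u_\varepsilon(x)=\varepsilon\log\int e^{(x\cdot y-v_\varepsilon(y))/\varepsilon}\nu'(dy),\qquad v_\varepsilon(y)=\varepsilon\log\int e^{(x\cdot y-u_\varepsilon(x))/\varepsilon}\mu'(dx).$$
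The entropic map $\nabla u_\varepsilon$ is the conditional mean of the entropic plan. We write $T_\varepsilon$ for the map of $(\mu,\nu)$. We write $\hat T_\varepsilon$ for the map of the empirical measures $(\mu_n,\nu_n)$ of independent i.i.d. samples $X_1,\dots,X_n\sim\mu$ and $Y_1,\dots,Y_n\sim\nu$, with $n\ge2$. This is the estimator computed by Sinkhorn's algorithm. Throughout,
$$h=\sqrt\varepsilon .$$

### 1.2 Previous results

**Estimation.** Hütter and Rigollet [HR] showed that the minimax squared $L^2$ risk for $C^\alpha$ maps is $n^{-2\alpha/(2\alpha+d-2)}$, up to logarithms. It is attained by wavelet and smoothed plug-in estimators [HR, MBNW], which are expensive to compute.

For $\hat T_\varepsilon$, Pooladian and Niles-Weed [PN] proved the rate $n^{-(\alpha+1)/(2(d+\alpha+1))}\log n$ for $1<\alpha\le3$. They assume finite Fisher information along the geodesic in place of our conditions on $\rho$ and $\partial\Omega$. At $\alpha=2$ their exponent is $3/(2d+6)$, against the minimax exponent $4/(d+2)$. To our knowledge this gap has remained open; see the survey [BMW]. Optimality is known when the target is finitely supported [PDN].

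Mordant [Mo] gives pointwise limit theorems with vanishing regularization, together with two-measure expansions that rest in part on a WKB ansatz. Bounds for the empirical potentials with polynomial dependence on $1/\varepsilon$ appear in [GNS] and, under a stability hypothesis, in [Be].

**Bias.** González-Sanz and Nutz [GN2] obtained uniform expansions with boundary layers for *quadratic* regularization of smooth marginals. In [GN2, §1.2] they conjecture two entropic analogues:

- a uniform expansion of the potentials, with corrector $\frac14(\log\det H-\int\log\det H\,d\mu)$;
- the rate $\|T_\varepsilon-T\|_{L^p}\asymp\varepsilon^{(1+1/p)/2}$.

Work on the entropic case is announced in [GN1]. The available entropic results include $L^2$ expansions of the potentials [Mo], an $L^2$ expansion of the map for log-concave marginals on $\mathbb R^d$ [MP], the locally uniform rate $\varepsilon^{1/(d+4)}$ [LR], and global Hessian bounds [CKX].

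**No regularization.** Empirical transport maps are uniformly consistent under regularity conditions [GS]. The standard passage from $L^2$ to $L^\infty$ (see [AGT]) gives a uniform error of order $W_2^{2/(d+2)}$. For a constant source density and away from the boundary, Goldman, Huesmann and Otto [GHO] control the displacement at the correct scale.

### 1.3 New results

Let $\gamma$ be the standard Gaussian density on $\mathbb R$. Lemma 2.1 provides a unique bounded $\varphi:[0,\infty)\to\mathbb R$ with
$$\int_0^\infty e^{\varphi(t)+\varphi(s)}\gamma(t-s)\,ds=1\qquad(t\ge0),\tag{1.1}$$
and $\varphi,\varphi'$ decay exponentially.

Let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. Choose $\delta_*>0$ so that $\delta$ is $C^2$ on $\{\delta\le3\delta_*\}$. Fix a Lipschitz cutoff $\chi$ equal to $1$ on $\{\delta\le\delta_*\}$ and to $0$ on $\{\delta\ge2\delta_*\}$. With $\mathbf n=\nabla\delta$ and $\kappa=(\mathbf n^TH^{-1}\mathbf n)^{1/2}$, define
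$$\Phi_h=\chi\,\varphi\Big(\frac{\delta}{h\kappa}\Big),\qquad B_h=-\chi\,\varphi'\Big(\frac{\delta}{h\kappa}\Big)\frac{\mathbf n}{\kappa}.$$
Both are $O(e^{-c\delta/h})$. We use three rates:

| | $d\ge3$ | $d=2$ |
|---|---|---|
| $\sigma_n(h)$ | $\sqrt{h^{2-d}\log n/n}$ | $n^{-1/2}\log n$ |
| $\Delta_n$ | $(\log n/n)^{\alpha/(2\alpha+d-2)}$ | $n^{-1/2}\log n$ |
| $\omega_n$ | $(\log n/n)^{1/d}$ | $n^{-1/2}(\log n)^{3/4}$ |

Constants depend only on $\Omega,\beta,\Lambda$ and on fixed auxiliary data such as $b$ and $\Omega'$ below. In particular, they are uniform over $\mathcal M$.

**Theorem 1 (Uniform expansion of the Sinkhorn estimator).** *Let $d\ge2$ and $b>0$. There are $C,h_0>0$ such that, if $n^{-1/d}(\log n)^3\le h\le h_0$, then with probability at least $1-n^{-b}$,*
$$\|\hat T_\varepsilon-T-hB_h\|_{L^\infty(\Omega)}\le C\big(h^\alpha+\sigma_n(h)\big).$$

**Theorem 2 (Minimax optimality).** *Let $d\ge2$, let $n$ be large, and take $h=(\log n/n)^{1/(2\alpha+d-2)}$.*

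*(a) For every compact $\Omega'\subset\operatorname{int}\Omega$ with nonempty interior,*
$$c\Delta_n\le\inf_{\check T}\sup_{\mathcal M}\mathbb E\|\check T-T\|_{L^\infty(\Omega')}\le\sup_{\mathcal M}\mathbb E\|\hat T_\varepsilon-T\|_{L^\infty(\Omega')}\le C\Delta_n .$$
*The infimum is over all estimators, including those that know $\mu$.*

*(b) If $\alpha\le3/2$, then $\mathbb E\|\hat T_\varepsilon-T\|^2_{L^2(\mu)}\le C\Delta_n^2$.*

*(c) Let $\bar X$ be the mean of the $X_i$, let $\tau_n=h\log^2n$, and put*
$$\tilde T(x)=2\hat T_\varepsilon\big(x+\tau_n(\bar X-x)\big)-\hat T_\varepsilon\big(x+2\tau_n(\bar X-x)\big).$$
*For every $\alpha\in(1,2]$, we have $\mathbb E\|\tilde T-T\|^2_{L^\infty(\Omega)}\le C\Delta_n^2\log^8n$.*

Parts (b) and (c) give the Hütter–Rigollet rate up to logarithms. Neither estimator uses knowledge of $\Omega$.

The next theorem explains the thresholds $3/2$ and $2$: the bias is of order $h^{3/2}$ in $L^2$, and in general of order $h^2$ in the interior.

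**Theorem 3 (Entropic bias).** *Let $d\ge1$ and $\varepsilon\to0$.*

*(a) $\|T_\varepsilon-T-hB_h\|_{L^\infty(\Omega)}\le Ch^\alpha$.*

*(b) Let $\beta=1$, and normalize by $\int(u_\varepsilon-u)\,d\mu=\int(v_\varepsilon-v)\,d\nu$. Put*
$$m_\varepsilon=\tfrac d4\log(2\pi\varepsilon)+\tfrac14\log\frac{\rho^2}{\det H}-\Phi_h,\qquad g_0=\tfrac14\Big(\log\det H-\int\log\det H\,d\mu\Big).$$
*Then, uniformly on $\Omega$,*
$$u_\varepsilon-u=\varepsilon(m_\varepsilon+g_0)+o(\varepsilon),\qquad (v_\varepsilon-v)\circ T=\varepsilon(m_\varepsilon-g_0)+o(\varepsilon).$$

*(c) Let $\beta=1$. Then $\|T_\varepsilon-T\|_{L^p(\mu)}\asymp\varepsilon^{(1+1/p)/2}$ for $1\le p\le\infty$. For $1<p<\infty$,*
$$h^{-(p+1)}\|T_\varepsilon-T\|_{L^p(\mu)}^p\to\int_0^\infty|\varphi'|^p\,dt\int_{\partial\Omega}\rho\,\kappa^{1-p}\,d\mathcal H^{d-1}.\tag{1.2}$$

*(d) If $u\in C^3(\Omega)$ and $\rho\in C^1(\Omega)$, then $T_\varepsilon=T+\frac\varepsilon2\nabla\log\rho+o(\varepsilon)$ locally uniformly in $\operatorname{int}\Omega$. Moreover, (1.2) holds for $p=1$ with $\frac12\int_\Omega|\nabla\rho|\,dx$ added to the right side.*

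The assumptions of [GN2] imply those of (d), by [GN2, Proposition 2.1]. So Theorem 3 proves both conjectures.

The last theorem covers the values of $\varepsilon$ below the range of Theorem 1, including $\varepsilon=0$.

**Theorem 4 (Uniform stability of optimal plans).**

*(a) Let $\mu',\nu'$ be probability measures on $\Omega$ and $T(\Omega)$ with $W_\infty(\mu',\mu)\le\omega$ and $W_\infty(\nu',\nu)\le\omega$, where $0<\omega\le\frac12$. For a continuous $V$ on $\operatorname{spt}\nu'$, put $U(x)=\max_{y\in\operatorname{spt}\nu'}(x\cdot y-V(y))$ and*
$$\Gamma=\{(x,y)\in\Omega\times\operatorname{spt}\nu':U(x)+V(y)-x\cdot y\le\omega^2\}.$$
*If some coupling of $\mu',\nu'$ is concentrated on $\Gamma$, then*
$$|y-T(x)|\le C\omega\log(1/\omega)\qquad\text{for all }(x,y)\in\Gamma .$$
*In particular, this bound holds on the support of every optimal plan for $\mu',\nu'$.*

*For $d\ge2$, $b>0$ and large $n$, the following hold with probability at least $1-n^{-b}$.*

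*(b) Every pair of the optimal quadratic matching satisfies $|Y_j-T(X_i)|\le C\omega_n\log n$. For all $\varepsilon>0$,*
$$\|\hat T_\varepsilon-T\|_{L^\infty(\Omega)}\le C\big(\omega_n+\sqrt{\varepsilon\log n}\big)\log n .$$

*(c) The Brenier map $T_n$ from $\mu$ to $\nu_n$ satisfies*
$$\|T_n-T\|_{L^\infty(\Omega)}\le C\begin{cases}(\log n/n)^{1/d},&d\ge3,\\ n^{-1/2}\log n,&d=2.\end{cases}$$

For $d\ge3$, (c) is sharp, because the sample leaves empty balls of radius $c\omega_n$. For $d=2$ it is minimax optimal by Theorem 2(a). We do not claim that the logarithms in Theorem 2(b,c) or Theorem 4(a,b) are optimal. Our constants come from compactness and are not explicit.

### 1.4 Method

We compare the entropic plan with an explicit approximate plan and rescale around the point where they differ most. A Liouville theorem shows that the limiting discrepancy is a constant drift. We then test the marginal constraints with the gradient of a Newtonian potential and find that this drift must be small. One such argument controls the bias and the sampling error together.

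The source coordinates, the half-space profile and the use of antisymmetry follow [GN2]. The Gaussian approximate plan goes back to Pal [Pa]. Proving estimates by blow-up follows Avellaneda–Lin [AL] and Simon [Si]. Linearizing the marginal constraint in weak form is in the spirit of [GHO, GMS].

We use three published results.

- **(S)** The Schrödinger system for a positive continuous kernel on a product of compact sets, with marginals of equal mass, has a continuous solution $(f,g)$. It is unique up to $(f+c,g-c)$. See [Nu].
- **(W)** For $d\ge2$, $b>0$ and a density bounded above and below on a bounded connected Lipschitz domain, $W_\infty(\mu_n,\mu)\le C\omega_n$ with probability $1-O(n^{-b})$. The constants depend only on $b$, the domain and the density bounds [GTS, Theorem 1.1].
- **(JCP)** A convex Alexandrov solution of $\det D^2U=1$ on $\mathbb R^d$ is a quadratic polynomial. This is the Jörgens–Calabi–Pogorelov theorem; see [Fi, Chapter 4].

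## 2. The half-space problem

Write $k(t,s)=e^{\varphi(t)+\varphi(s)}\gamma(t-s)$.

**Lemma 2.1.** *Equation (1.1) has a unique bounded solution. It is smooth, it satisfies $|\varphi(t)|+|\varphi'(t)|\le Ce^{-ct}$, and*
$$-\varphi'(t)=\int_0^\infty(s-t)k(t,s)\,ds.\tag{2.1}$$
*In particular $\varphi'(0)<0$.*

*Proof.* By (S) and symmetry, the analogue of (1.1) on $[0,m]$, $m\in\mathbb N$, has a solution $\varphi_m$. Integrating it over a unit interval $I\subset[0,m]$ gives $\gamma(1)(\int_Ie^{\varphi_m})^2\le1$. The formula
$$e^{-\varphi_m(t)}=\int_0^m\gamma(t-s)e^{\varphi_m(s)}ds$$
now gives, in turn, $\varphi_m\ge-C$, then $\varphi_m\le C$, then $|\varphi_m'|\le C$. A subsequential limit solves (1.1). Any bounded solution is smooth, and differentiating (1.1) gives (2.1).

Next suppose that $W$ is a symmetric kernel with $W(t,s)\asymp\gamma(t-s)$, that $q$ is bounded, and that
$$\int_0^\infty W(t,s)(q(t)+q(s))\,ds=F(t).$$
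Let $\zeta(t)=e^{-a|t-t_0|}$. Multiplying by $\zeta^2q$ and symmetrizing gives
$$2\int\zeta^2qF=\iint W\big[(\zeta q)(t)+(\zeta q)(s)\big]^2+\iint W\,(\zeta(t)-\zeta(s))^2q(t)q(s).$$
The first term on the right is at least $c\|\zeta q\|_2^2$, because $\gamma$ is positive definite and $\int_0^\infty\gamma(t-s)\,ds\ge\frac12$. The second is $O(a^2\|\zeta q\|_2^2)$. For small $a$ we get $\|\zeta q\|_2\le C\|\zeta F\|_2$.

By the mean value theorem for the exponential, the difference of two bounded solutions satisfies such an equation with $F=0$. This proves uniqueness. Likewise $q=\varphi$ satisfies one with $F(t)=\int_t^\infty\gamma$, so $\|\zeta\varphi\|_2\le Ce^{-at_0}$. The decay follows by applying Cauchy–Schwarz at $t=t_0$ to
$$e^{-\varphi(t)}-1=\int_0^\infty\gamma(t-s)(e^{\varphi(s)}-1)\,ds-F(t)$$
and to its derivative. ∎

The *model operator* $P$ on $\mathbb R^d$ is convolution with the standard Gaussian. On $\mathbb R^{d-1}\times[0,\infty)$ it is Gaussian convolution in the first $d-1$ variables, with kernel $k$ in the last. Call a vector *tangential* if translation by it maps the domain onto itself.

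**Lemma 2.2 (Liouville theorem).** *Let $F,G$ be continuous, with $|F(\xi)+G(\xi')|\le C(1+|\xi-\xi'|)$, $F=-PG$ and $G=-PF$. Then $F=-G$ is affine with tangential gradient.*

*Proof.* The function $S=F+G$ is bounded and satisfies $2S=(P^2-P)S$. The densities of $P(\xi,\cdot)$ and $P^2(\xi,\cdot)$ are bounded below on the part of $B(\xi,1)$ inside the domain. Their $L^1$ distance is therefore at most $2-c$, and so $S=0$. Thus $F=PF$ and $|F(\xi)-F(\xi')|\le C(1+|\xi-\xi'|)$.

*The half-line.* Subtract $F(0)$. For compactly supported Lipschitz $\zeta$ on $[0,\infty)$, symmetry of $k$ gives
$$\iint k(t,s)(F(s)-F(t))(\zeta(s)-\zeta(t))=0.\tag{2.2}$$
Take $\zeta=(m-t)_+$ and extend $F$ by zero to $\mathbb R$. By the decay of $\varphi$, replacing $k$ by $\gamma(t-s)$ and $[0,\infty)^2$ by $\mathbb R^2$ changes the integral by $O(1)$, uniformly in $m$. Hence $\int F\,(\gamma*\zeta-\zeta)=O(1)$. The function $\gamma*\zeta-\zeta$ is the translate by $m$ of a fixed function with Gaussian decay and integral $\frac12$. So $F(m)=O(1)$, and $F$ is bounded.

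Now use (2.2) with $F\zeta_m^2$ in place of $\zeta$, where $\zeta_m=(1-t/m)_+$. This gives
$$\iint k\,\big[(F\zeta_m)(s)-(F\zeta_m)(t)\big]^2=\iint k\,F(s)F(t)(\zeta_m(s)-\zeta_m(t))^2\le C/m .$$
By Fatou's lemma, $F$ is constant.

*The general case.* For tangential $a$, the function $F_a=F(\cdot+a)-F$ is bounded and equals $P^mF_a$. In the tangential variables, $P^m$ is Gaussian convolution with variance $m$. So tangential increments of $F_a$ are $O(m^{-1/2})$ for every $m$, and they vanish. On $\mathbb R^d$ this shows that $F_a$ is constant. On the half-space, $F_a$ depends only on the last variable, and it is constant by the half-line case.

This constant is additive and continuous in $a$, so it equals $p\cdot a$ for a tangential $p$. Finally, $F-p\cdot\xi$ is $P$-invariant and independent of the tangential variables. Hence it is constant too. ∎

## 3. Excluding a constant drift

For $x_0\in\Omega$ and $0<R\le1$, put $\Theta(x)=(R+|x-x_0|)^{-1}$. Then $\Theta(z)\le(1+|x-z|/R)\Theta(x)$. For $a>0$ and $s\ge0$,
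$$\int_\Omega\Theta^d\le C\log\frac2R,\qquad\int_\Omega\Theta^{d+a}\le C_aR^{-a},\qquad\int_{\{\delta=s\}}\Theta^{d-1+a}\,d\mathcal H^{d-1}\le C_aR^{-a}.\tag{3.1}$$
The last bound holds because $\{\delta=s\}$ is the boundary of a convex set, so its area in a ball of radius $r$ is at most $Cr^{d-1}$. By the coarea formula it gives $\int_\Omega\Theta^de^{-c\delta/h}\le Ch/R$.

A *test function of scale $R$* is a $\psi\in C^2(\Omega)$ such that, for some $x_0\in\Omega$,
$$|\nabla^i\psi|\le\Theta^{d-1+i}\qquad(i=0,1,2).$$
Every polynomial is a constant multiple of a test function of scale $1$. Put
$$A=\rho H^{-1},\qquad\mathcal E(w,\psi)=\int_\Omega A\nabla w\cdot\nabla\psi\,dx .$$

We need one special family of test functions. Let $\mathbb H_0\supset\Omega$ be the tangent half-space at a boundary point nearest to $x_0$, and let $A_0=A(x_0)$. Let $\mathfrak r$ be the reflection in $\partial\mathbb H_0$ that is orthogonal for the metric $A_0^{-1}$. Let $E$ be the fundamental solution of $-\operatorname{div}(A_0\nabla\,\cdot\,)$, and let $\theta_R$ be a standard mollifier of radius $R$. Fix $\zeta\in C_c^\infty(B_1)$ equal to $1$ on $B_{1/2}$. For $1\le L\le1/R$, define the vector-valued function
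$$\Psi_{x_0,R,L}(x)=\zeta(L(x-x_0))\big[\Psi^0(x)+\Psi^0(\mathfrak rx)\big],\qquad\Psi^0(x)=\nabla(E*\theta_R)(x-x_0).$$
On $\mathbb H_0$ we have $|\mathfrak rx-x_0|\ge c|x-x_0|$. Hence each component of $\Psi_{x_0,R,L}$ is $C$ times a test function of scale $R$, with $C$ independent of $x_0,R,L$. The bracket has zero $A_0$-conormal derivative on $\partial\mathbb H_0$.

**Blow-up convention.** We will consider sequences $(u_j,\rho_j)\in\mathcal M$, points $x_j\in\Omega$ and scales $s_j\to0$, often dropping the index. After passing to a subsequence, the following hold:

- $H_j$ and $\rho_j$ converge uniformly, $x_j$ converges, and $H_j(x_j)\to H_\infty$;
- $(\Omega-x_j)/s_j$ converges to a set $\Omega_\infty$, which is $\mathbb R^d$ or a half-space with inward normal $\mathbf n_\infty$.

Call $p\in\mathbb R^d$ *admissible* if $\Omega_\infty=\mathbb R^d$ or $p\cdot H_\infty^{-1}\mathbf n_\infty=0$. Equivalently, $\xi\mapsto p\cdot\xi$ has tangential gradient in the coordinates $H_\infty^{1/2}\xi$. Rescaled variables always range over $(\Omega-x_j)/s_j$.

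**Lemma 3.1.** *Let $w_j$ be $1$-Lipschitz on $\Omega$, with $w_j(x_j)=0$ and $\mathcal E(w_j,\psi)\to0$ for every polynomial $\psi$. Then $w_j\to0$ uniformly.*

*Suppose also that $p$ is admissible and that, for every $m$,*
$$\limsup_j\sup_{|\xi|\le m}\big|s_j^{-1}w_j(x_j+s_j\xi)-p\cdot\xi\big|\le2 .$$
*Then for every $L\ge1$, with $C_*$ depending only on $\Omega,\beta,\Lambda$,*
$$|p|\le C_*L^{-\beta}+\limsup_j\big|\mathcal E(w_j,\Psi_{x_j,Ls_j,L})\big| .$$

*Proof.* Any uniform subsequential limit $w$ satisfies $\int A\nabla w\cdot\nabla\psi=0$ for all polynomials $\psi$, where $A$ is the limiting coefficient. Polynomials are dense in $H^1(\Omega)$. So $w$ is constant, and hence zero.

Fix $L$, and write $x_0=x_j$, $R=Ls_j$ and $\Psi=\Psi_{x_0,R,L}$. Extend $w_j$ to $\mathbb H_0$ by composing with the nearest-point projection onto $\Omega$. Then extend it to $\mathbb R^d$ by $w_j\circ\mathfrak r=w_j$.

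Replacing $A$ by $A_0$ in $\mathcal E(w_j,\Psi)$ costs at most $C\int_{B(x_0,1/L)}|x-x_0|^{\beta-d}dx\le CL^{-\beta}$.

Replacing $\Omega$ by $\mathbb H_0$ costs at most $C/L$, because $|(\mathbb H_0\setminus\Omega)\cap B(x_0,r)|\le Cr^{d+1}$. Indeed, this set is empty unless $r>\delta(x_0)$, and in that case it lies within $2r$ of the point of tangency.

Now integrate by parts on $\mathbb H_0$. The terms that contain derivatives of the cutoff, which include the boundary term, are at most $C_L\|w_j\|_\infty=o(1)$. For large $j$ the remaining term is
$$\int_{\mathbb R^d}w_j(x)\nabla\theta_R(x-x_0)\,dx=\int_{\mathbb R^d}s_j^{-1}w_j(x_0+s_j\xi)\nabla\theta_L(\xi)\,d\xi .$$
By admissibility, $p\cdot\xi$ is invariant under the limiting reflection. So the hypothesis on $w_j$ also holds for its extension, and the last integral is $-p+O(1/L)+o(1)$. ∎

## 4. An approximate plan

We write target points as $y=T(z)$, so that both marginals become $\mu$. The duality gap is
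$$D(x,z)=u(x)+v(Tz)-x\cdot Tz=\int_0^1t\,(z-x)^TH\big(x+t(z-x)\big)(z-x)\,dt .$$
For $h\le\frac12$, define the positive continuous kernel
$$K(x,z)=(2\pi h^2)^{-d/2}\Big(\frac{\det H(z)}{\rho(x)\rho(z)}\Big)^{1/2}\exp\Big(-\frac{D(x,z)}{h^2}+\Phi_h(x)+\Phi_h(z)\Big).$$

The symbol $\mathcal G$ stands for $Ch^{-d}e^{-c|x-z|^2/h^2}$, with constants that may change from line to line. It absorbs factors that grow at most exponentially in $|x-z|/h$. In particular, it absorbs powers of $\Theta(z)/\Theta(x)$ when $R\ge h$. Let $\gamma_m^h$ be the density of $N(0,h^2H(m)^{-1})$.

We have $K\le\mathcal G$. For $x,z,m\in\Omega$, the Hölder bounds and the inequality $|e^{-a}-e^{-a'}|\le|a-a'|e^{-\min(a,a')}$ give
$$\rho(x)\rho(z)K(x,z)=\rho(m)\gamma_m^h(z-x)\,e^{\Phi_h(x)+\Phi_h(z)}+O\big((h+|x-m|)^\beta\mathcal G\big).\tag{4.1}$$
Extend the left side by zero outside $\Omega\times\Omega$. For $x,z\in\mathbb R^d$ and $m\in[x,z]\cap\Omega$, it follows that
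$$\rho(x)\rho(z)K(x,z)=\rho(m)\gamma_m^h(z-x)+O\big((h^\beta+e^{-c\delta(m)/h})\mathcal G\big).\tag{4.2}$$
Here we used $|\Phi_h|\le Ce^{-c\delta/h}$, and that $|x-z|\ge\delta(m)$ if $x$ or $z$ lies outside $\Omega$.

Since $\varphi'$ and $t\varphi'(t)$ are bounded, $|\Phi_h(x)-\Phi_h(x')|\le C(|x-x'|/h+|x-x'|^\beta)$. Using (4.1) twice with $m=x$, we get
$$|K(x',z')-K(x,z)|\le(\omega/h+h^\beta)\,\mathcal G\qquad\text{if }|x-x'|,|z-z'|\le\omega\le h.\tag{4.3}$$

**Lemma 4.1.** *Uniformly on $\Omega$, both $\int K(x,z)\mu(dz)$ and $\int K(x,z)\mu(dx)$ equal $1+O(h^\beta)$. Moreover,*
$$\int(Tz-Tx)K(x,z)\,\mu(dz)=hB_h(x)+O(h^\alpha).$$

*Proof.* We treat the integrals in $z$. The integral in $x$ is handled in the same way, because the main term of (4.1) is symmetric. Note that $Tz-Tx=H(x)(z-x)+O(|z-x|^\alpha)$. If $\delta(x)\ge\delta_*/2$, the claims follow from (4.2) with $m=x$.

Otherwise, we may restrict to $|z-x|\le\delta_*/2$. There the signed distance of $z$ to $\partial\Omega$ is $l(z)+O(|z-x|^2)$, where $l(z)=\delta(x)+\mathbf n(x)\cdot(z-x)$. By convexity, $l\ge0$ on $\Omega$. Therefore
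$$\Phi_h(z)=\varphi\Big(\frac{l(z)}{h\kappa(x)}\Big)+O\big(h^\beta(1+|z-x|/h)^2\big).$$
The set $\{l\ge0\}\setminus\Omega$ lies in $\{0\le l(z)\le C|z-x|^2\}$, which has $\mathcal G$-mass $O(h)$. So, after using (4.1) with $m=x$, we may integrate over $\{l\ge0\}$.

Substitute $z=x+hH(x)^{-1/2}\xi$. Then $l(z)/(h\kappa)=t+e\cdot\xi$, where $t=\delta(x)/(h\kappa)$ and $e=H^{-1/2}\mathbf n/\kappa$ is a unit vector. By (1.1) and (2.1), the resulting measure has mass $1$ and mean $-\varphi'(t)e$. Finally, $-hH^{1/2}\varphi'(t)e=hB_h(x)$. ∎

The next lemma bounds the difference between the two marginals of $K\,d\mu\,d\mu$. Antisymmetry alone would lose a factor $\log(1/h)$.

**Lemma 4.2.** *Let $\psi$ be a test function of scale $R\in[h,1]$, and put*
$$\ell_0(\psi)=\iint(\psi(x)-\psi(z))K(x,z)\,\mu(dx)\mu(dz).$$
*Then $|\ell_0(\psi)|\le Ch^\alpha$. If $\beta=1$, then $|\ell_0(\psi)|\le Ch^2\big(h/R+h\log(1/h)\big)$.*

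*Proof.* Write $z=x+h\xi$ and $m_t=x+th\xi$. Set
$$S=\tfrac12\log\frac{K(x,z)}{K(z,x)}=-\int_0^1(t-\tfrac12)\,\xi^TH(m_t)\xi\,dt+\tfrac14\log\frac{\det H(z)}{\det H(x)} .$$
Let $\bar K$ be the logarithmic mean of $K(x,z)$ and $K(z,x)$. It lies between them, so it satisfies (4.1) and (4.2). Antisymmetrizing gives
$$\ell_0(\psi)=\iint(\psi(x)-\psi(z))\,S\bar K\,d\mu\,d\mu .$$

*Case $\beta=1$.* For almost every $(x,\xi)$, integration by parts in $t$ gives $S=h\int_0^1q_{t,m_t}(\xi)\,dt$, where
$$q_{t,m}(\xi)=-\tfrac12t(1-t)D^3u(m)[\xi,\xi,\xi]+\tfrac14\nabla\log\det H(m)\cdot\xi .$$
For each $t$, change variables from $(x,z)$ to $(m,\xi)=(m_t,\xi)$. Replace $\psi(x)-\psi(z)$ by $-h\nabla\psi(m)\cdot\xi$, and then use (4.2). The total error is at most
$$Ch^2\int_\Omega\big[h\Theta^{d+1}+(h+e^{-c\delta/h})\Theta^d\big]\le Ch^2\big(h/R+h\log(1/h)\big).$$
The main term is $-h^2\int\nabla\psi(m)\cdot\mathbb E[\xi\bar q_m(\xi)]\,\mu(dm)$, where $\xi\sim N(0,H(m)^{-1})$ and $\bar q_m=\int_0^1q_{t,m}\,dt$. Gaussian integration by parts and Jacobi's formula give, for polynomials $q$,
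$$\mathbb E[H\xi\,q(\xi)]=\mathbb E\nabla q(\xi),\qquad\mathbb E\,D^3u[\xi,\xi,\cdot\,]=\nabla\log\det H.\tag{4.4}$$
Since $\nabla\bar q_m=-\frac14D^3u[\xi,\xi,\cdot\,]+\frac14\nabla\log\det H$, the main term vanishes.

*Case $\beta<1$.* We have $|S|\le Ch^\beta(1+|\xi|)^3$. Replace $\psi(x)-\psi(z)$ by $-h\nabla\psi(x)\cdot\xi$. On $\Omega\times\Omega$, replace $\rho(x)\rho(z)\bar K$ by $\rho(x_0)\gamma_{x_0}^h(z-x)$, using (4.1). The total error is at most
$$Ch^\alpha\int_\Omega\big[h\Theta^{d+1}+\Theta^{d-\beta}+e^{-c\delta/h}\Theta^d\big]\le Ch^\alpha .$$

Because $\int_0^1(t-\frac12)\,dt=0$, the function $S$ is a superposition of differences $F(x+th\xi)-F(x)$, with coefficients polynomial in $\xi$. Here $F$ is an entry of $H$, or $\log\det H$, minus its value at $x_0$. Thus $|F|\le C\Theta^{-\beta}$. It remains to show that
$$I=\int_{\Omega_\xi}\nabla\psi(x)\big[F(x+th\xi)-F(x)\big]\,dx,\qquad\Omega_\xi=\Omega\cap(\Omega-h\xi),$$
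is $O(h^\beta(1+|\xi|)^C)$.

Shift the variable in the first term of $I$. Both $\Omega_\xi$ and $\Omega_\xi+th\xi$ lie between $\{\delta\ge h|\xi|\}$ and $\Omega$. By (3.1) with $a=1-\beta$,
$$|I|\le C(1+|\xi|)^C\Big(h\int_\Omega\Theta^{d+1-\beta}+\int_{\{\delta<h|\xi|\}}\Theta^{d-\beta}\Big)\le C(1+|\xi|)^{C}hR^{\beta-1}.$$
Since $R\ge h$, this finishes the proof. ∎

## 5. Stability of the approximate plan

Let $\mu_1,\mu_2$ be probability measures on $\Omega$ with $W_\infty(\mu_i,\mu)\le\omega\le h$, and put $\eta=\omega/h+h^\beta$. By coupling $\mu_i$ with $\mu$, our integral bounds for $\mathcal G$, $\Theta$ and $e^{-c\delta/h}$ over $\Omega$ also hold for $\mu_i$ when $R\ge h$. Define the residuals
$$r_1(x)=\int K(x,z)\mu_2(dz)-1,\qquad r_2(z)=\int K(x,z)\mu_1(dx)-1,$$
$$\ell(\psi)=\int\psi r_1\,d\mu_1-\int\psi r_2\,d\mu_2 .$$
For $t\in[0,1]$, consider the following system for all $x,z\in\Omega$:
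$$\int\big(e^{f(x)+g(z)}-1\big)K\,\mu_2(dz)=-tr_1(x),\qquad\int\big(e^{f(x)+g(z)}-1\big)K\,\mu_1(dx)=-tr_2(z).\tag{5.1}$$
This is a Schrödinger system with marginals $(1+(1-t)r_i)\mu_i$, which have equal mass. By (S) it determines $f(x)+g(z)$. Put
$$N(t)=\max_{x,z\in\Omega}\frac{|f(x)+g(z)|}{1+|x-z|/h}.$$
Then $N(0)=0$. The solutions inherit from $\log K$ and $r_i$ a modulus of continuity independent of $t$. So $N$ is continuous, by compactness and uniqueness.

At $t=1$, the function $e^{f(x)+g(z)}K(x,z)$ is the density at $(x,Tz)$ of the entropic plan of $(\mu_1,T_\#\mu_2)$. If $N(1)\le1$, the corresponding entropic map $T'$ therefore satisfies
$$T'(x)-T(x)=\int(Tz-Tx)e^{f(x)+g(z)}K\,\mu_2(dz)=\int(Tz-Tx)K\,\mu_2(dz)+O(hN(1)).\tag{5.2}$$
Our goal is to bound $N(1)$. We first show that (5.1) is close to a Neumann problem.

**Lemma 5.1.** *Let $(f,g)$ solve (5.1), with $N(t)\le\lambda$ for some $\lambda\in(0,1]$. There is a $1$-Lipschitz $w$ with $|f-\lambda w/h|\le\lambda$ and $|g+\lambda w/h|\le2\lambda$. For every test function $\psi$ of scale $R\in[h,1]$,*
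$$|\mathcal E(w,\psi)|\le\frac{|\ell(\psi)|}{h\lambda}+C\Big(\frac hR+(\lambda+\eta)\log\frac1h\Big).$$

*Proof.* Take $w(x)=\min_z\{|x-z|-hg(z)/\lambda\}$. Then $f-\lambda\le\lambda w/h\le-g\le f+\lambda$, which gives the first assertion. Hence
$$f(x)+g(z)=\tfrac\lambda h(w(x)-w(z))+e_1(x)+e_2(z),\qquad|e_i|\le2\lambda .$$
By (5.1),
$$\iint(\psi(x)-\psi(z))\big(e^{f(x)+g(z)}-1\big)K\,d\mu_1d\mu_2=-t\ell(\psi).$$
We split the left side into three parts. Note that $|\psi(x)-\psi(z)|K\le h\Theta^d(x)\mathcal G$.

*The nonlinear part.* Replacing $e^{f+g}-1$ by $f+g$ costs $Ch\lambda^2\int\Theta^d\le Ch\lambda^2\log(1/h)$.

*The terms $e_i$.* Consider $\int(\psi(x)-\psi(z))K\,\mu_2(dz)$. By (4.3), replacing $\mu_2$ by $\mu$ costs $C\eta h\Theta^d(x)$. Next expand $\psi$ to first order at $x$ and use (4.2) with $m=x$. Since the Gaussian is centered,
$$\Big|\int(\psi(x)-\psi(z))K\,\mu_2(dz)\Big|\le Ch\big[(\eta+e^{-c\delta/h})\Theta^d+h\Theta^{d+1}\big](x).$$
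So $e_1$ contributes at most $Ch\lambda(\eta\log(1/h)+h/R)$. The same argument with $m=z$ handles $e_2$.

*The main part.* This is $\lambda/h$ times
$$\iint(\psi(x)-\psi(z))(w(x)-w(z))K\,d\mu_1d\mu_2 .$$
By (4.3), replacing both measures by $\mu$ changes this integral by $O(\eta h^2\log(1/h))$. Write $z=x+h\xi$. Almost everywhere,
$$w(z)-w(x)=h\int_0^1\nabla w(x+sh\xi)\cdot\xi\,ds .$$
For each $s$, change variables to $m=x+sh\xi$ and $\xi$. Replace $\psi(z)-\psi(x)$ by $h\nabla\psi(m)\cdot\xi$, and use (4.2). The Gaussian covariance of $\xi$ is $H(m)^{-1}$, so the integral equals
$$h^2\mathcal E(w,\psi)+O\big(h^2(h/R+\eta\log(1/h))\big).$$
Add the three parts and divide by $h\lambda$. ∎

In the next two propositions all data depend on an index $j$, including $(u,\rho)\in\mathcal M$. Limits are taken as $j\to\infty$.

**Proposition 5.2 (Blow-up).** *Consider solutions of (5.1) and points $x_j\in\Omega$. Suppose that:*

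- *$h\to0$, $N(t)\le\lambda$, and $(\lambda+\eta)\log(1/h)\to0$;*
- *$\ell(\psi)=o(h\lambda)$ for every polynomial $\psi$;*
- *$r_1$ and $r_2$ are $o(\lambda)$ uniformly on $\Omega\cap B(x_j,mh)$, for every $m$.*

*Then there is $p\in\mathbb R^d$ such that, along a subsequence and uniformly for bounded $\xi,\xi'$,*
$$\lambda^{-1}\big(f(x_j+h\xi)+g(x_j+h\xi')\big)\to p\cdot(\xi-\xi').$$
*Moreover, for every $L\ge1$,*
$$|p|\le C_*L^{-\beta}+\limsup_j\frac{|\ell(\Psi_{x_j,Lh,L})|}{h\lambda}.$$

*Proof.* Use the blow-up convention with $s_j=h$. Put
$$F_j(\xi)=\frac{f(x_j+h\xi)-f(x_j)}\lambda,\qquad G_j(\xi)=\frac{g(x_j+h\xi)+f(x_j)}\lambda .$$
Then $|F_j(\xi)+G_j(\xi')|\le1+|\xi-\xi'|$. Since $F_j(0)=0$, both functions are bounded by $2+|\xi|$.

Let $\mu_{i,j}$ be the image of $\mu_i/(h^d\rho(x_j))$ under $x\mapsto(x-x_j)/h$. These measures have bounded mass on unit balls. Since $\omega/h\to0$, they converge vaguely to Lebesgue measure on $\Omega_\infty$.

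The kernels $k_j(\xi,\xi')=h^d\rho(x_j)K(x_j+h\xi,x_j+h\xi')$ have a common Gaussian bound. By (4.1), they converge uniformly on bounded sets to a continuous kernel. In the coordinates $H_\infty^{1/2}\xi$, and up to a rigid motion, the limit defines the model operator $P$.

Dividing (5.1) by $\lambda$ gives, uniformly on bounded sets,
$$F_j(\xi)=-\int G_j(\xi')k_j(\xi,\xi')\,\mu_{2,j}(d\xi')+o(1),$$
and the analogous equation for $G_j$. Hence $F_j$ and $G_j$ are locally equicontinuous up to errors $o(1)$. A subsequence converges uniformly on bounded sets to continuous functions with $F=-PG$ and $G=-PF$. By Lemma 2.2, $F(\xi)=-G(\xi)=p\cdot\xi$ with $p$ admissible.

Let $w$ be given by Lemma 5.1, and put $w_j=w-w(x_j)$. Then $|h^{-1}w_j(x_j+h\xi)-F_j(\xi)|\le2$. Lemma 5.1 with $R=1$ gives $\mathcal E(w_j,\psi)\to0$ for polynomials. Now apply Lemma 3.1, followed by Lemma 5.1 with $R=Lh$. The term $C/L$ is absorbed by enlarging $C_*$. ∎

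Fix $L_*\ge1$ with $C_*L_*^{-\beta}\le\frac14$. Fix $h$-nets $\mathcal N_h\subset\Omega$ of cardinality at most $Ch^{-d}$.

**Proposition 5.3 (Stability).** *Suppose that $h\to0$, $\tau>0$ and $(\tau+\eta)\log(1/h)\to0$. Suppose also that*
$$\|r_1\|_\infty+\|r_2\|_\infty=O(\tau),\qquad\max_{x_0\in\mathcal N_h}|\ell(\Psi_{x_0,L_*h,L_*})|=O(h\tau),$$
*and that $\ell(\psi)=O_\psi(h\tau)$ for every monomial $\psi$. Then $N(1)=O(\tau)$.*

*Proof.* Otherwise $N(1)/\tau\to\infty$ along a subsequence. Put
$$\lambda=\min\big\{N(1),\sqrt{\tau/\log(1/h)}\big\}.$$
Then $\tau=o(\lambda)$ and $\lambda\log(1/h)\to0$. By continuity there is $t$ with $N(t)=\lambda$. Let $(f,g)$ be the corresponding solution.

Divide a segment $[x,z]$ into $k\le1+|x-z|/h$ steps of length at most $h$, with endpoints $y_0=x,\dots,y_k=z$. Then
$$f(x)+g(z)=\sum_{i=0}^{k-1}\big(f(y_i)+g(y_{i+1})\big)-\sum_{i=1}^{k-1}\big(f(y_i)+g(y_i)\big).$$
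It follows that some pair with $|x-z|\le h$ has $|f(x)+g(z)|\ge\lambda/2$.

Choose $x_j\in\mathcal N_h$ within $h$ of this $x$, and apply Proposition 5.2. Its first conclusion gives $|p|\ge\frac12$. Its second conclusion, with $L=L_*$, gives $|p|\le\frac14$. This is a contradiction. ∎

## 6. Proofs of Theorems 1–3

### Proof of Theorem 1

Let $\mu_1=\mu_n$ and $\mu_2=(T^{-1})_\#\nu_n$. These are independent empirical measures of $\mu$. Taking $h_0$ small forces $n$ to be large. By (W), we may work on the event
$$W_\infty(\mu_i,\mu)\le\omega:=C\omega_n\le h .$$

Suppose $|q|\le C(h+|\cdot-x_0|)^{1-d}$ and $nh^d\ge\log n$. Then $\|q\|_\infty\le Ch^{1-d}$. Also $\int q^2d\mu$ is at most $Ch^{2-d}$ for $d\ge3$, and at most $C\log n$ for $d=2$. For every $b'$, Bernstein's inequality gives
$$\Big|\int q\,d(\mu_i-\mu)\Big|\le C_{b'}\sigma_n(h)\qquad\text{with probability at least }1-n^{-b'}.\tag{6.1}$$

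*Local sums.* Apply (6.1) to $hK(x,\cdot)$, $hK(\cdot,x)$ and $(T-Tx)K(x,\cdot)$. These functions are $\beta$-Hölder in $x$, with constants polynomial in $n$. A union bound over a net of polynomial size therefore makes the estimates uniform in $x$. With $\tau=h^\beta+\sigma_n(h)/h$, Lemma 4.1 then gives
$$\|r_1\|_\infty+\|r_2\|_\infty\le C\tau,\qquad\sup_x\Big|\int(Tz-Tx)K\,\mu_2(dz)-hB_h(x)\Big|\le Ch\tau.\tag{6.2}$$

*Test functions.* For a test function $\psi$ of scale $R\ge h$, write
$$\ell(\psi)-\ell_0(\psi)=\int(q_1-\psi)\,d(\mu_1-\mu)+\int(q_2+\psi)\,d(\mu_2-\mu),$$
where
$$q_1(x)=\int(\psi(x)-\psi(z))K\,\mu(dz),\qquad q_2(z)=\int(\psi(x)-\psi(z))K\,\mu_1(dx).$$
When $W_\infty(\mu_1,\mu)\le h$, we have $|q_i|\le Ch\Theta^d\le C\Theta^{d-1}$. So (6.1) applies to the first term, and it applies to the second conditionally on $\mu_1$. With Lemma 4.2 this gives $|\ell(\psi)|\le C_{b'}h\tau$.

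Use this bound for the $O(n)$ functions $\Psi_{x_0,L_*h,L_*}$, $x_0\in\mathcal N_h$. Enumerate the monomials, and use it for the $k$-th one with $b'=b+1+k$. For large $n$, the event on which all the above bounds hold has probability at least $1-n^{-b}$.

*Conclusion.* Suppose the theorem fails with $C=j$ and $h_0=1/j$ for every $j$. Then there are models, parameters $h\to0$ and $n$, and samples in the above events, such that
$$\|\hat T_\varepsilon-T-hB_h\|_\infty/(h\tau)\to\infty .$$
The condition $h\ge n^{-1/d}\log^3n$ gives $\tau+\eta\le2h^\beta+C(\log n)^{-2}$ and $\log(1/h)\le\log n$. So Proposition 5.3 applies and yields $N(1)=O(\tau)$. Now (5.2) and (6.2) give a contradiction. ∎

### Proof of Theorem 2

*Upper bounds.* Since $\alpha>1$, the chosen $h$ lies in the range of Theorem 1, and $h^\alpha+\sigma_n(h)\le C\Delta_n$. Take $b=2$. The exceptional event is negligible, because $\hat T_\varepsilon$ takes values in the convex hull of $T(\Omega)$.

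The upper bound in (a) follows from $|B_h|\le Ce^{-c/h}$ on $\Omega'$. Part (b) follows from $\|hB_h\|_{L^2(\mu)}^2\le Ch^3$.

For (c), note that $\delta$ is concave. So $\delta(\bar X)\ge\int\delta\,d\mu_n\ge c$, except on an event of exponentially small probability. Both evaluation points then have $\delta\ge c\tau_n$, where $|B_h|\le Ce^{-c\log^2n}$. Finally, $|2T(x+y)-T(x+2y)-T(x)|\le C|y|^\alpha$, and $\tau_n^\alpha\le C\Delta_n\log^4n$.

*Lower bound.* We adapt the perturbations of [HR]. Let $\mu$ be uniform. Fix $F\in C_c^\infty(B_1)$ that equals the first coordinate on $B_{1/2}$. For $d\ge3$, put
$$a(x)=c\,r^{2+\beta}F(x/r),\qquad r^{2\beta+d}=\log n/n .$$
For $d=2$, put $r=n^{-1/8}$ and
$$a(x)=c\,n^{-1/2}\sum_ssF(x/s),$$
where $s$ runs over the powers of $2$ in $[n^{-1/4},r]$. The Hessians of these summands are supported on annuli with disjoint interiors.

In both cases $a$ is supported in $B_r$, and
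$$\|D^2a\|_{C^{0,\beta}}\le Cc,\qquad\int|D^2a|^2\le Cc^2\frac{\log n}n,\qquad|\nabla a(0)|\asymp c\Delta_n .$$

Choose $J\asymp r^{-d}$ disjoint balls $B(x_i,r)\subset\Omega'$, and let $u_i=\frac12|x|^2+a(x-x_i)$. For small $c$ these models belong to $\mathcal M$. Their maps are separated by a constant multiple of $\Delta_n$ in $L^\infty(\Omega')$. Each $\nabla u_i$ is a diffeomorphism of $\Omega$, so the targets $\nu^{(i)}$ satisfy
$$n\,\mathrm{KL}(\nu^{(i)}\|\mu)\le n\,\chi^2(\nu^{(i)}\|\mu)\le Cn\int|D^2a|^2\le\tfrac1{10}\log J$$
for small $c$. Fano's inequality [Ts, Theorem 2.5] gives the lower bound. ∎

### Proof of Theorem 3

Take $\mu_1=\mu_2=\mu$, so that $\omega=0$ and $\ell=\ell_0$. By Lemmas 4.1 and 4.2, Proposition 5.3 applies with $\tau=h^\beta$. Thus $N(1)\le Ch^\beta$, and (5.2) gives (a).

For the rest of the proof, $\beta=1$, $t=1$ and $\lambda=Ch\ge N(1)$. By Lemma 4.2, for every polynomial $\psi$ and every $L$,
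$$\ell(\psi)=o(h\lambda),\qquad\frac{|\ell(\Psi_{x_0,Lh,L})|}{h\lambda}\le\frac CL+o(1).\tag{6.3}$$

*(b)* By (6.3) and Lemmas 5.1 and 3.1, the oscillation of $w$ tends to zero. Since $f=Cw+O(h)$ and $g=-Cw+O(h)$, the functions $f$ and $-g$ equal a common constant up to a uniform $o(1)$. Compare $e^{f+g}K$ with $e^{(x\cdot Tz-u_\varepsilon(x)-v_\varepsilon(Tz))/\varepsilon}$. For some constant $c_\varepsilon$,
$$\frac{u_\varepsilon-u}\varepsilon=\tfrac d4\log(2\pi\varepsilon)+\tfrac12\log\rho-\Phi_h+c_\varepsilon+o(1),$$
$$\frac{(v_\varepsilon-v)\circ T}\varepsilon=\tfrac d4\log(2\pi\varepsilon)+\tfrac12\log\frac\rho{\det H}-\Phi_h-c_\varepsilon+o(1).$$
The normalization gives $c_\varepsilon\to-\frac14\int\log\det H\,d\mu$. This proves (b).

*(c)* Use normal coordinates at $\partial\Omega$ and the decay of $\varphi'$. For $1\le p<\infty$, they show that $h^{-1}\int|B_h|^pd\mu$ converges to the right side of (1.2), which is positive. The remainder $O(h^2)$ in (a) is $o(h^{1+1/p})$ when $p>1$. This proves (1.2). For $p=1$ and $p=\infty$, the upper bounds follow from (a). The lower bounds follow from (a) on the strip $\{\delta\le h\}$, since $\varphi'(0)\ne0$.

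*(d)* Let $x$ range over a compact subset of $\operatorname{int}\Omega$, and write $z=x+h\xi$. Taylor expansion gives
$$\rho(z)K(x,z)=\gamma_x^h(z-x)\big(1+hq(\xi)\big)+o(h)\mathcal G,$$
$$q(\xi)=\tfrac12\nabla\log(\rho\det H)(x)\cdot\xi-\tfrac13D^3u(x)[\xi,\xi,\xi].$$
The function $\rho(z)K(z,x)$ has the same expansion with another odd polynomial. Hence $r_1$ and $r_2$ are $o(h)$ locally uniformly in the interior.

The first two terms of $Tz-Tx$ are $hH\xi+\frac12h^2D^3u[\xi,\xi,\cdot\,]$. So (4.4) gives
$$\int(Tz-Tx)K\,\mu(dz)=h^2\big(\mathbb E\nabla q+\tfrac12\nabla\log\det H\big)+o(h^2)=\tfrac12h^2\nabla\log\rho+o(h^2).$$

For any sequence $x_j$ in the compact set, Proposition 5.2 applies. By (6.3), letting $L\to\infty$ gives $p=0$. By dominated convergence, the error term in (5.2) is then $o(h^2)$ at $x_j$. This proves the interior expansion.

For the $L^1$ limit, use this expansion on $\{\delta\ge\delta_0\}$ and use (a) on $\{\delta<\delta_0\}$. The remainder on the strip is $O(\delta_0h^2)$. Let $h\to0$ and then $\delta_0\to0$. ∎

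## 7. Proof of Theorem 4

### Part (a)

The assertion about optimal plans follows from the general one by Kantorovich duality. Let $\pi$ be the given coupling. Put
$$\mu_1=\mu',\qquad\mu_2=(T^{-1})_\#\nu',\qquad a=U-u,\qquad M=\max\{|x-z|:(x,Tz)\in\Gamma\}.$$
Then $W_\infty(\mu_2,\mu)\le\Lambda\omega$. For $(x,y)\in\Gamma$,
$$U(x'')\ge U(x)+y\cdot(x''-x)-\omega^2\qquad\text{for all }x''\in\mathbb R^d.\tag{7.1}$$
At points $x\in\Omega$ where $U$ is differentiable, $(x,\nabla U(x))\in\Gamma$. So $a$ is $\Lambda M$-Lipschitz on $\Omega$.

Suppose, for a contradiction, that $M/(\omega\log(1/\omega))\to\infty$ along a sequence of data. Then $\omega\to0$.

**Step 1: $M\to0$.** Translate the targets and add constants so that $u$, $U$ and $T$ vanish at a fixed point of $\Omega$. Then pass to subsequential limits. By (7.1), the limit of $\pi$ is a coupling of $\mu,\nu$ concentrated on the subdifferential of the limit of $U$. By the uniqueness in Brenier's theorem, $U=u$ on $\Omega$ in the limit. For a limit $(x,z)$ of maximizing pairs, (7.1) with $x''=z$ gives $D(x,z)\le0$. Hence $x=z$.

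**Step 2: the linearized equation.** Take random variables with $(x,Tz)\sim\pi$, $x'\sim\mu$ and $|x-x'|\le\omega$. Put $e=Tz-Tx-\nabla a(x')$. For a test function $\psi$ of scale $R\in[M,1]$,
$$\psi(z)-\psi(x)=\nabla\psi(x')\cdot H(x')^{-1}(Tz-Tx)+O\big(M^2\Theta^{d+1}(x')+M^\alpha\Theta^d(x')\big).$$
Taking expectations gives
$$|\mathcal E(a,\psi)|\le\Big|\int\psi\,d(\mu_2-\mu_1)\Big|+C\,\mathbb E\big[\Theta^d(x')|e|\big]+C\Big(\frac{M^2}R+M^\alpha\log\frac1M\Big).\tag{7.2}$$
We claim that the first two terms on the right are at most $C\omega\log(1/M)$, which is $o(M)$. For the first, this follows by coupling each $\mu_i$ with $\mu$.

For the second, we use that the gradient of a convex function has small local oscillation on average; compare [CDM]. We always have $|e|\le2\Lambda M$. By (3.1), the strip $\{\delta(x')\le4\omega\}$ therefore contributes at most $CM\omega/R\le C\omega$.

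Off the strip, let $J(x')$ be the average of $U-U(x')$ over $B(x',4\omega)$. Let $Z\ge0$ be $U$ minus its tangent plane at $x'$. By Jensen's inequality, $Z\le2^dJ(x')$ on $B(x',2\omega)$. Use (7.1) with $x''-x$ of length $\omega$ in the direction of $Tz-\nabla U(x')$. This gives $\omega|Tz-\nabla U(x')|\le2^dJ(x')+\omega^2$, and so
$$|e|\le C\big(\omega+J(x')/\omega\big).$$

Put $\Theta_*=\Theta^d\mathbf 1_{\{\delta>4\omega\}}$ on $\Omega$, and extend it by zero. We bound $\int\Theta_*J$ using $U=u+a$. The contribution of $u$ is at most $C\omega^2\log(1/M)$. The contribution of $a$ is half the average over $|y|<4\omega$ of
$$\int\Theta_*(x)\big[a(x+y)-2a(x)+a(x-y)\big]dx=\int\big[\Theta_*(x-y)-\Theta_*(x)\big]\big[a(x)-a(x-y)\big]dx .$$
By (3.1), $\Theta_*$ has total variation at most $C/R$. So this integral is $O(\omega R^{-1}\cdot M\omega)=O(\omega^2)$. The claim follows, and (7.2) becomes
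$$|\mathcal E(a,\psi)|\le CM^2/R+o(M).\tag{7.3}$$

**Step 3: blow-up.** Choose $(x^*,Tz^*)\in\Gamma$ with $|x^*-z^*|=M$. Choose a power of two $s\in[M,2M]$ and any $x_j\in\Omega$ with $|x_j-x^*|=o(M)$. Use the blow-up convention at $x_j$ with scale $s$. The functions
$$a_j(\xi)=s^{-2}\big(a(x_j+s\xi)-a(x_j)\big)$$
are $\Lambda$-Lipschitz. A subsequence converges to a Lipschitz function $a_\infty$ on $\Omega_\infty$.

To identify $a_\infty$, use linear coordinates in which $H_\infty=I$. The function $U_\infty=\frac12|\xi|^2+a_\infty$ is the limit of
$$s^{-2}\big[U(x_j+s\xi)-U(x_j)-sT(x_j)\cdot\xi\big],$$
so it is convex. Let $(\xi,\xi')$ be any limit of rescaled pairs $(x,z)$ with $(x,Tz)\in\Gamma$. Since $\omega=o(s)$, (7.1) gives
$$U_\infty(\xi'')\ge U_\infty(\xi)+\xi'\cdot(\xi''-\xi)\qquad(\xi''\in\Omega_\infty).\tag{7.4}$$

The rescaled plans have bounded displacement. After normalization, both of their marginals converge vaguely to Lebesgue measure on $\Omega_\infty$. By (7.4), a vague limit of the plans is induced by $\nabla U_\infty$. So $\nabla U_\infty$ preserves Lebesgue measure on $\Omega_\infty$.

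If $\Omega_\infty$ is a half-space, move it to $\{\xi_d\ge0\}$ by the same rigid motion in source and target. The potential keeps the form $\frac12|\xi|^2+a_\infty$, and $\partial_dU_\infty\ge0$. Its even extension is therefore convex, and its gradient preserves Lebesgue measure on $\mathbb R^d$.

In either case we have a convex function on $\mathbb R^d$ whose gradient preserves Lebesgue measure. The slopes that are subgradients at two different points form a null set. Hence $|\partial U_\infty(Q)|=|Q|$ for Borel sets $Q$, and $U_\infty$ is an Alexandrov solution of $\det D^2U_\infty=1$.

By (JCP), $U_\infty$ is quadratic. Since $a_\infty$ is Lipschitz, it is affine. In the half-space case its gradient is tangential, by evenness. Undoing the rigid motion, $a_\infty(\xi)=p\cdot\xi$ with $p$ admissible.

The rescaled pair $(x^*,z^*)$ converges along a subsequence to $(0,\xi')$ with $\xi'\ne0$. Taking $\xi''=\xi'$ in (7.4) gives $p\cdot\xi'\ge\frac12|\xi'|^2$. So $p\ne0$.

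Return to the original coordinates and apply Lemma 3.1 to $w_j=(a-a(x_j))/(\Lambda s)$. By (7.3) with $R=1$, $\mathcal E(w_j,\psi)\to0$ for polynomials. By (7.3) with $R=Ls$, the lemma gives $|p|\le CL^{-\beta}$ for every integer $L\ge1$. So $p=0$, a contradiction. ∎

### Part (b)

The statement on matchings follows from (a) and (W). For the entropic map, put $\omega=C\omega_n+\sqrt{3\varepsilon\log n}$. We may assume $\omega\le\frac12$, since otherwise the bound is trivial.

Take $V=\hat v_\varepsilon$. Then $\hat u_\varepsilon\ge U-\varepsilon\log n$. So the density $e^{(x\cdot y-\hat u_\varepsilon(x)-\hat v_\varepsilon(y))/\varepsilon}$ is at most $ne^{-\omega^2/\varepsilon}\le n^{-2}$ off $\Gamma$.

By Birkhoff's theorem, the entropic plan is a convex combination of permutation plans. A permutation plan that is not concentrated on $\Gamma$ has mass at least $1/n$ outside $\Gamma$. Since the entropic plan has mass at most $n^{-2}$ there, some permutation plan is concentrated on $\Gamma$. Part (a) now gives
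$$|\hat T_\varepsilon(x)-T(x)|\le C\omega\log(1/\omega)+Cn^{-2}\qquad(x\in\Omega).\qquad∎$$

### Part (c)

The claimed rate is $\sigma_n(\omega_n)\ge\omega_n$. Repeat the proof of (a) with $\mu_1=\mu$, $\omega=C\omega_n$ and $\pi=(\mathrm{id},\nabla U)_\#\mu$, where $\nabla U=T_n$. We can take $x'=x$, so that $e=0$ in (7.2).

Apply (6.1), with $h=\omega_n$, to all the functions $\Psi_{x_0,Ls,L}$ for which:

- $x_0\in\mathcal N_{\omega_n}$;
- $s\ge\omega_n$ is a power of two;
- $L$ is a positive integer with $L^2s\le1$.

There are polynomially many of them. Apply (6.1) also to the monomials, as in the proof of Theorem 1. With probability at least $1-n^{-b}$, the bound (W) holds and $|\int\psi\,d(\mu_2-\mu)|=O(\sigma_n(\omega_n))$ for all these functions. For monomials, the constant depends on the monomial.

Suppose that $M/\sigma_n(\omega_n)\to\infty$ along a sequence of such samples. Then $\omega=o(M)$, and (7.2) gives (7.3) for these functions. If we choose $x_j\in\mathcal N_{\omega_n}$, Step 3 uses no other test functions. We reach the same contradiction. ∎
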